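\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\title{Self-similar collapse of a spherical cavity\\ in a compressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the self-similar collapse of an empty spherical cavity in an isentropic fluid, a problem that Hunter solved numerically in 1960. For every adiabatic index $\gamma>3/2$ we construct a solution that is real analytic up to the vacuum boundary and across the sonic surface. The speed of the boundary becomes infinite at collapse.

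The flow is a travelling wave in logarithmic variables and is governed by a planar system. We show that for $\gamma\ge5/3$ its orbits are ordered in a frame attached to the sonic point. This yields the structure of the set of similarity exponents, which we also determine explicitly for smaller $\gamma$. The exponents fill an interval for $\gamma\le7$. For $\gamma\ge12$ the exponent is unique, and it converges to Rayleigh's value as $\gamma\to\infty$.
\end{abstract}

\textbf{Keywords:} collapsing cavity, compressible Euler equations, physical vacuum, self-similar solutions, ordering of orbits

\section{Introduction}
We consider the radial isentropic Euler equations in three dimensions,
\begin{equation}\label{euler}
u_t+uu_r+\ell\,cc_r=0,\qquad \ell\,(c_t+uc_r)+c\,(u_r+2u/r)=0,\qquad \ell=\frac2{\gamma-1},
\end{equation}
for $t<0$ and $r>R(t)$. Here $u$ is the velocity, $c$ is the sound speed, the density is $c^\ell$, and $\gamma>1$. The ball $r<R(t)$ is empty, and its boundary moves with the fluid:
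\begin{equation}\label{bc}
c(R(t),t)=0,\qquad u(R(t),t)=\dot R(t).
\end{equation}
We look for self-similar solutions with $R(t)=(-t)^{1/\lambda}$ and $\lambda>1$, so that $\dot R\to-\infty$ as $t\nearrow0$.

The exponent $\lambda$ is not fixed by dimensional analysis. The profile must leave the vacuum, where the equations degenerate, and then cross a sonic point, where they are singular. This point moves with $\lambda$, and it can be a focus, a node or a saddle. At a node, the orbits generally have only finitely many derivatives.

For an incompressible liquid, Rayleigh \cite{Ray} found $1/\lambda=2/5$. Hunter \cite{H60} formulated the compressible problem and computed $1/\lambda\approx0.5552$ for water, $\gamma=7$. In \cite{H63} he considered other indices and identified $\gamma=3/2$ as the threshold between uniform and accelerated collapse. Brushlinskii and Kazhdan \cite{BK} and Lazarus \cite{L} described the phase portraits in detail, including the continua of non-analytic solutions. In these works the connection between the vacuum and the sonic point is found by numerical integration. We know of no proof that an analytic connection exists, even for $\gamma=7$.

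Several neighbouring problems have been treated rigorously. Smooth implosions without a cavity were constructed in \cite{MRRS,BCG}, and Guderley's converging shock was constructed for $\gamma\le3$ in \cite{JLS}. A recent overview of such scenarios is given in \cite{CCSV}. Closest to our problem is the work of Jenssen and Tsikkou \cite{JT}, who use trapping regions to obtain non-isentropic cavity flows under algebraic conditions on the parameters.

Our approach comes from the analysis of biofilm fronts by Mitra, Hughes, Sonner, Eberl and Dockery \cite{M}. They pass to a planar system by means of a first integral, write the orbit issuing from the sharp front as a graph, and prove that these graphs are ordered with respect to the wave speed. Here the vacuum boundary is the sharp front and $1/\lambda$ is the speed. Since the target of the orbit moves with $\lambda$, we prove the ordering after a rescaling that holds the sonic point fixed. Two further ideas are borrowed. Parabolic barriers for minimal speeds go back to \cite{HR}. Locating a smooth orbit at a node by a continuity argument is the strategy of \cite{MRRS,BCG}, and Taylor polynomials serve as barriers in \cite{BCG}. None of our proofs uses a computer.

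Section \ref{s2} contains the reduction and the main theorems. In Section \ref{s3} we order the orbits and describe the exponents. Section \ref{s4} completes the construction of analytic solutions, and Section \ref{s5} discusses the results.

\section{Preliminaries and main results}\label{s2}
\begin{assumption}[Similarity ansatz]
For $\lambda=1+\mu>1$ and $s=\ln r-\lambda^{-1}\ln|t|\ge0$,
\[
u=-\frac r{\lambda|t|}\,U(s),\qquad c^2=\frac{r^2}{\lambda^2t^2}\,Q(s).
\]
\end{assumption}
Thus $(U,Q)$ is a travelling wave in the variables $(\ln r,\ln|t|)$. With $W=1-U$ and $'=d/ds$, system \eqref{euler} becomes
\begin{equation}\label{ode}
WU'+U(W+\mu)=\ell Q+\tfrac\ell2Q',\qquad \tfrac\ell2WQ'=Q\,(U'+E),\qquad E:=3U-\ell(W+\mu).
\end{equation}

\begin{definition}[Collapsing cavity]
A \emph{collapsing cavity} with exponent $\lambda$ is a locally Lipschitz solution of \eqref{ode} on $[0,\infty)$ that is $C^1$ on some interval $[0,s_0]$ and satisfies
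\[
U(0)=1,\quad Q(0)=0,\qquad U<1\text{ and }Q>0\text{ for }s>0,\qquad (U,Q)(\infty)=(0,0).
\]
We denote by $\Lambda(\gamma)$ the set of all $\lambda>1$ for which one exists.
\end{definition}
The conditions at $s=0$ express \eqref{bc}. Letting $s\searrow0$ in \eqref{ode} gives
\begin{equation}\label{slopes}
Q'(0)=2\mu/\ell,\qquad W'(0)=2(3-\ell\mu)/(2+\ell).
\end{equation}
In particular $\partial_rc^2>0$ at the boundary, which is the physical vacuum condition.

\subsection{Auxiliary quantities and reductions}
We call a state \emph{subsonic} if $Q>W^2$ and \emph{supersonic} if $Q<W^2$. Off the sonic line $Q=W^2$, system \eqref{ode} reads
\begin{equation}\label{ds}
W'=\frac P{Q-W^2},\qquad \frac\ell2\frac{Q'}Q=-\ell-\frac G{Q-W^2},
\end{equation}
where $G=2UW-\mu(U+\ell W)$ and
\begin{equation}\label{P}
\begin{aligned}
P&=(3U-\ell\mu)Q-UW(W+\mu)\\
&=(3U-\ell\mu)(Q-W^2)+WG=\tfrac{U(W+\mu)}W(Q-W^2)+\tfrac QWG.
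\end{aligned}
\end{equation}
Equations \eqref{ode} also give the mass and Bernoulli identities
\begin{align}
\big(\ln(Q^{\ell/2}W)\big)'&=E/W,\label{mass}\\
e^{2s}\big[U(2-U)-\ell Q\big]&=1+2(2-\lambda)\int_0^se^{2\sigma}U(\sigma)\,d\sigma.\label{bern}
\end{align}
From \eqref{mass} and the first line of \eqref{P} we get, off the sonic line,
\begin{equation}\label{turn}
P'=\tfrac2\ell\,U(W+\mu)E\qquad\text{wherever }P=0.
\end{equation}

The points of the sonic line with $G=0$ and $0<U<1$ are the \emph{sonic points}. We label them by $\zeta=\ell W/U>0$ and put
\[
p=\frac\zeta{1+\zeta},\qquad \xi=\frac\zeta\ell,\qquad \alpha=3-2p,\qquad U_*=\frac1{1+\xi},\qquad W_*=\frac\xi{1+\xi}.
\]
The point $(U_*,W_*^2)$ is a sonic point exactly when
\begin{equation}\label{mu}
\mu=\mu(\zeta):=\frac{2\zeta}{(1+\zeta)(\ell+\zeta)}=2(1-p)W_*=\frac{2pU_*}\ell.
\end{equation}
We have $\mu(\zeta)=\mu(\ell/\zeta)$, and $\mu(\zeta)$ increases on $(0,\sqrt\ell\,]$. The function $E$ increases with $U$, and
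\begin{equation}\label{Estar}
E(U_*)=U_*(3-\zeta^2)/(1+\zeta).
\end{equation}

\begin{lemma}[The first sonic point]\label{first}
A collapsing cavity is subsonic on an interval $(0,s_*)$, and at $s_*$ it reaches a sonic point.
\end{lemma}
\begin{proof}
It is subsonic for small $s$ by \eqref{slopes} and supersonic for large $s$. Let $s_*$ be the first time on the sonic line. On $(0,s_*)$ we have $U>0$, since $U'>0$ at subsonic states with $U=0$. As $W'$ is bounded, \eqref{P} gives $G=0$ at $s_*$. This excludes $U(s_*)=0$.
\end{proof}

\subsection{Main theorems}
\begin{theorem}[Existence of analytic cavities]\label{T1}
For every $\gamma>3/2$ there is a collapsing cavity that is real analytic on $[0,\infty)$ and satisfies $U'<0<U$. Moreover, $Ue^{\lambda s}$ and $Qe^{2\lambda s}$ are analytic functions of $e^{-\lambda s}$ at $0$, with positive values there.
\end{theorem}
Hence $u$ and $c^2$ are analytic on $\{t\le0,\ r\ge R(t)\}\setminus\{(0,0)\}$. At $t=0$, both $-u$ and $c$ are positive multiples of $r^{1-\lambda}$.

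\begin{theorem}[The set of exponents]\label{T2}
Let $\lambda_M=1+2/(1+\sqrt\ell)^2$.
\begin{enumerate}
\item[(i)] If $1<\gamma\le5/3$, then $\Lambda(\gamma)=\big(1,(\ell+3)/(\ell+\sqrt3)\big)$.
\item[(ii)] If $\gamma>5/3$, there is $\lambda_c\in(1,\lambda_M]$ such that $\Lambda(\gamma)$ is either $[\lambda_c,\lambda_M]$ or $\{\lambda_c\}$.
\item[(iii)] If $5/3<\gamma\le7$, then $\Lambda(\gamma)=[\lambda_c,\lambda_M]$ with $\lambda_c<\lambda_M$. If $\gamma\ge12$, then $\Lambda(\gamma)=\{\lambda_c\}$.
\item[(iv)] If $\gamma\ge5/2$, there is a solution as in Theorem \ref{T1} with $\lambda=\lambda_c$.
\item[(v)] $\lambda_c\to5/2$ as $\gamma\to\infty$.
\end{enumerate}
\end{theorem}

\section{The existence of collapsing cavities}\label{s3}
\subsection{The phase--plane}
Fix $\zeta>0$, let $\mu=\mu(\zeta)$, and introduce the coordinates $(y,q)$ by
\[
W=W_*Y,\qquad Y=1-y,\qquad U=U_*(1+\xi y),\qquad Q=W_*^2q.
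\]
The vacuum is the point $(1,0)$ and the sonic point is $(0,1)$. We have
\[
G=U_*W_*\,y\,(h-2\xi y),\qquad h:=2(1-p)(\zeta^2/\ell-1)=2(p\xi-1+p),
\]
and \eqref{ds} becomes
\[
y'=-\frac{\cP}{\xi(q-Y^2)},\qquad q'=\frac{2q\cL}{\zeta(q-Y^2)},
\]
where
\[
\cP=(\alpha+3\xi y)q-(1+\xi y)Y(\alpha-y),\qquad \cL=-\zeta(q-Y^2)-y(h-2\xi y).
\]
Define the \emph{residual} $\cR$ of a curve $q=\bar q(y)$ by $y\cR=-\frac\ell2\bar q_y\cP-\bar q\cL$, with $\cP$ and $\cL$ evaluated on the curve. An orbit meeting the curve satisfies
\begin{equation}\label{cross}
(q-\bar q)'=-\frac{2y\,\cR}{\zeta(q-Y^2)}.
\end{equation}
We only use subsonic states with $y>0$ and supersonic states with $y<0$. In both cases, \emph{the curve is crossed downwards where $\cR>0$ and upwards where $\cR<0$.}

Next we write $q=Y(1+\tau y)$. The two regions just mentioned then form the set $\tau>-1$. We have $\cP=YyD$ and $\cL=yL$, with
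\begin{align*}
D&=d+\xi(1+3\tau)y,& d&=1+\alpha\tau+2p\xi=\alpha(1+\tau)+h,\\
L&=e+\big(2\xi+\zeta(1+\tau)\big)y,& e&=-h-\zeta(1+\tau).
\end{align*}
Consequently $W'=U_*D/(1+\tau)$, and wherever $D\ne0$,
\begin{equation}\label{scalar}
y(1-y)\frac{d\tau}{dy}=\frac{2B(y,\tau)}{\ell D},\qquad B:=\tfrac\ell2(1-\tau+2\tau y)D-(1+\tau y)L.
\end{equation}
The curve $\tau\equiv a$ has residual $YB(y,a)$. Expanding $B=B_0+B_1y+B_2y^2$ gives
\begin{align}
B_0(\tau)&=-\tfrac{\ell\alpha}2\tau^2+\big(\ell(1-p)+p\big)\tau+\tfrac\ell2-2+p+2\zeta+2p\xi,\label{B0}\\
2B_1(\tau)&=\ell\tau(1+\tau)d-\xi(\ell+4+3\ell\tau^2)\qquad\text{if }B_0(\tau)=0,\label{B1}\\
B_2(\tau)&=2\xi\tau(\ell\tau-1).\label{B2}
\end{align}
We shall need the values
\begin{gather}
B_0(-1)=(\ell+1)h,\qquad B_0(1/\ell)=\frac{(\ell+1)(\ell-3+4\zeta)}{2\ell},\label{values}\\
B(1,\tau)=\tfrac\ell2(\alpha+3\xi)(1+\tau)(\tau-\tau_b),\qquad 1+\tau_b:=\frac{2\gamma(1-p)}{3-2pU_*}.\label{taub}
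\end{gather}
Since $3-2pU_*>\alpha$ and $\gamma=1+2/\ell$, it follows that
\begin{equation}\label{tb}
\tau_b<1/\ell\qquad\text{whenever }\ell+2p\ge1.
\end{equation}

The concave parabola $B_0$ has its vertex at
\[
\tau_0=\frac{\ell+\zeta}{\ell(3+\zeta)}>0.
\]
When its roots are real, we call them $\tau_-\le\tau_+$. For $\ell\le4$ and $\tau\ge0$,
\begin{equation}\label{mono}
\partial_pB_0\ge\ell\tau(\tau-1)+3>0.
\end{equation}
By \eqref{values}, $\tau_-<1/\ell<\tau_+$ if $\ell\ge3$, and $\tau_-<-1$ if and only if $\zeta>\sqrt\ell$. For $\ell<3$, the maximum $B_0(\tau_0)$ increases with $\zeta$ and is negative at $\zeta=0$. It therefore has one zero $\zeta_d$. The roots are real exactly for $\zeta\ge\zeta_d$, and $\tau_+$ is strictly increasing there. Finally,
\begin{equation}\label{half}
B_0(0)\ge\frac\ell2+\frac1{3\ell}-\frac23>0\qquad\text{for }\zeta\ge\tfrac12.
\end{equation}
Thus $\zeta_d<\min\{1/2,\sqrt\ell\}$.

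\subsection{Analytic orbits at the singular points}
We use the Briot--Bouquet theorem \cite{Hille}. Let $F(y,\chi)$ be analytic near the origin with $F(0,0)=0$, and suppose that $F_\chi(0,0)$ is not a positive integer. Then $y\chi_y=F$ has exactly one analytic solution with $\chi(0)=0$. This solution depends on parameters continuously, or analytically, if $F$ does, and its radius of convergence is locally bounded below. If $F_\chi(0,0)<0$, no other solution tends to $0$ as $y\searrow0$, because differences of solutions grow in that direction.

At the vacuum, \eqref{slopes} gives $\tau\to\tau_b$. At $(y,\tau)=(1,\tau_b)$ we have $\frac\ell2D=L=2(1-p)(1+\xi)>0$. By \eqref{taub}, the theorem applies to \eqref{scalar} in the variable $Y$, with $F_\chi<0$. Hence for each $\mu(\zeta)$ there is exactly one solution that is $C^1$ at the vacuum. It is analytic there, and $\tau$ is analytic in $(Y,\zeta)$. We call it the \emph{vacuum orbit}.

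At $y=0$, for a root $a\ge0$ of $B_0$, the number that plays the role of $F_\chi$ is
\begin{equation}\label{theta}
\vartheta=\frac{2B_0'(a)}{\ell d}=\frac{2(1-p+p/\ell-\alpha a)}d,\qquad d=d(a)>0.
\end{equation}
For $a=\tau_+$ we have $\vartheta\le0$. So there is an analytic orbit with $\tau(0)=\tau_+$, which we call the \emph{fast orbit}. Any analytic orbit with $\tau(0)\ge0$ has $W'>0$ at the sonic point, and hence is analytic in $s$ there.

Suppose that an analytic orbit $q$ has $\tau(0)=a$, and that $\bar q$ is a polynomial with $q-\bar q=O(y^{k+1})$ and residual $\cR_ky^k+O(y^{k+1})$, where $k\ge1$ and $k>\vartheta$. Linearizing the equation $\frac\ell2q_y\cP+q\cL=0$ about $\bar q$ gives
\begin{equation}\label{local}
q-\bar q=\frac{2\cR_k}{\ell d\,(k-\vartheta)}\,y^{k+1}+O(y^{k+2}).
\end{equation}

\subsection{The orbit connecting with the vacuum}
Let $\cF$ be the set of $\zeta$ for which the vacuum orbit stays subsonic until it reaches $y=0$ with $q>1$. Let $\cS$ be the set of $\zeta$ for which it stays subsonic with $y>0$ until it reaches the sonic point $(0,1)$ at a finite $s$.

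\begin{lemma}[Behaviour of the vacuum orbit]\label{vac}
Suppose that $\ell<3$ or $\zeta<\sqrt3$. Then $W'>0$ on the vacuum orbit as long as it is subsonic with $y\ge0$, and one of the following holds:
\begin{enumerate}
\item[(i)] $\zeta\in\cF$;
\item[(ii)] $\zeta\in\cS$, and $\tau$ converges to a root of $B_0$ in $[-1,\infty)$;
\item[(iii)] $\zeta>\sqrt\ell$, and the orbit meets the sonic line at a point with $y>0$ and $G\ge0$.
\end{enumerate}
If $\zeta\in\cS$ and $\zeta\le\sqrt\ell$, the orbit is Lipschitz up to the sonic point.
\end{lemma}
\begin{proof}
Let $\zeta_1=\min\{\zeta,\ell/\zeta\}$, so that $\zeta_1<\sqrt3$. For $U\ge U_*(\zeta_1)$, the function $E$ has a positive lower bound by \eqref{Estar}. There $P$ stays positive by \eqref{turn}, and $Q^{\ell/2}W$ grows at least exponentially by \eqref{mass}. On the rest of the range $y\ge0$ we have $G\ge0$, so $W'\ge U$ by \eqref{P}. Also, $Q$ is bounded by \eqref{ds}.

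Therefore the orbit leaves $\{y>0,\ q>Y^2\}$ at a finite $s$, and it has a limit by \eqref{mass}. If the limit is on the sonic line with $y>0$, then $P>0$ forces $G\ge0$ there, and so $h>0$.

Let $\zeta\in\cS$. A level of $\tau$ that is not a root of $B_0$ can be crossed in only one direction when $y$ is small. Hence $\tau$ has a limit in $[-1,\infty]$. A finite limit must be a root, because $dy/y$ is not integrable. If $\tau\to\infty$, then $q_y=-2(1+\tau y)L/(\ell D)$ is bounded. This gives $q-1=O(y)$, a contradiction.

If $\zeta\le\sqrt\ell$, then $G\le0$, so $0<W'\le U(W+\mu)/W$. Then $Q'$ is bounded by \eqref{ode}.
\end{proof}

\begin{lemma}[Barriers]\label{bar}\leavevmode
\begin{enumerate}
\item[(i)] If $\tau_b<a$, $0\le a\le1/\ell$ and $B_0(a)\ge0$, then $y>0$ and $\tau<a$ on the vacuum orbit until it meets the sonic line. In particular $\zeta\notin\cF$.
\item[(ii)] If $\ell<3$, $\zeta\ge\zeta_d$, $a\ge\tau_+$, $B_1(a)<0$ and $B_2(a)\le0$, then $\zeta\in\cF$.
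\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{B2} and \eqref{taub}, $B(\cdot,a)$ is concave and positive at $y=1$. It is therefore positive on $(0,1]$, and \eqref{cross} applies.

(ii) Now $B(\cdot,a)<0$ on $(0,1]$. Hence $\tau_b>a$, and $\tau>a$ along the orbit. This excludes case (iii) of Lemma \ref{vac}. Case (ii) would require $\tau\to a=\tau_+$ from above. But $B<0$ for small $y>0$ and $\tau$ slightly above $\tau_+$, so $\tau$ increases there as $y$ decreases.
\end{proof}

\subsection{Ordering of the orbits with respect to $\zeta$}
\begin{theorem}[The ordering of the orbits]\label{order}
Let $\ell\le3$. Wherever the vacuum orbit is a subsonic graph $q(y;\zeta)$ with $W'>0$ and $0\le y<1$, we have $\partial_\zeta q<0$.
\end{theorem}
\begin{proof}
We use $p$ as the parameter. Since $U_*$ decreases, $\partial_p(pU_*)<U_*$. Thus
\[
\partial_p\ln(1+\tau_b)<-\frac1{1-p}+\frac{2U_*}{3-2pU_*}<0,
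\]
which proves the claim near $y=1$. Put $v=(1/\zeta+y/\ell)^{-1}$ and $S=\alpha-y$. By \eqref{mass},
\[
\frac{d\ln q}{d\ln Y}=\frac2\ell\Big(\frac{\mathcal E}{\mathcal A}-1\Big),\qquad
\mathcal E=\frac EU=3-vS,\qquad
\mathcal A=\frac{W'}U=\frac{(3-(\alpha-1)v)q-YS}{q-Y^2}.
\]
At fixed $(y,q)$ we have $\partial_pv=v^2/p^2$ and $\partial_p\alpha=-2$. It follows that
\[
(q-Y^2)(\mathcal E\,\partial_p\mathcal A-\mathcal A\,\partial_p\mathcal E)=\frac{v^2Y}{p^2}\,\Omega,\qquad
\Omega=(3-2p^2)q+6\Big(1-p+\frac{py}\ell\Big)^2-S^2.
\]
Using $q>Y^2$ and $\ell\le3$, we obtain
\[
\Omega>(3-2p^2)Y^2+6(1-p)^2+4p(1-p)y-(Y+2-2p)^2=2(1-p^2)y^2\ge0.
\]
Hence $\partial_p(\mathcal E/\mathcal A)<0$. So $\partial_p\ln q$ solves a linear equation in $Y$ with a negative source, and it stays negative as $Y$ increases.
\end{proof}

\begin{proposition}[The orbits that reach the sonic point]\label{S}
Let $\ell<3$. There is $\zeta_c\in[\zeta_d,1)$ such that $\cF=(0,\zeta_c)$ and
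\[
\cS=[\zeta_c,\sqrt\ell\,]\quad\text{if }\zeta_c\le\sqrt\ell,\qquad \cS=\{\zeta_c\}\quad\text{if }\zeta_c>\sqrt\ell.
\]
At $\zeta_c$ we have $\tau\to\tau_+$. If $\zeta_c>\zeta_d$, the vacuum orbit at $\zeta_c$ is the fast orbit.
\end{proposition}
\begin{proof}
By Theorem \ref{order}, decreasing $\zeta$ moves the graph away from the sonic line $q=Y^2$. So its domain cannot shrink, and $\cF$ is an open interval $(0,\zeta_c)$. It contains $(0,\zeta_d)$ by Lemma \ref{vac}. By \eqref{values} and \eqref{tb}, Lemma \ref{bar}(i) applies at $\zeta=1$ with $a=1/\ell$. Hence $\zeta_c\le1$.

Suppose that case (iii) of Lemma \ref{vac} occurs at $\zeta_c$. Then $\ell/\zeta_c\in\cF$, so the orbit meets the sonic line where $G>0$. At such a point the equation for $dQ/dW$ is regular, with value $-2W/\ell$, so the crossing is transversal. It persists for nearby $\zeta$, which is impossible. Thus $\zeta_c\in\cS$.

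Suppose next that $\tau\to\tau_-<\tau_+$ at $\zeta_c$. Choose $a\in(\tau_0,\tau_+)$ and a small $y_0$ such that $\tau(y_0)<a$ and $B(\cdot,a)>0$ on $[0,y_0]$. These inequalities persist for nearby $\zeta$ and keep them out of $\cF$, which is again impossible. So $\tau\to\tau_+$. If $\zeta_c>\zeta_d$, then $\vartheta<0$, and this characterizes the fast orbit. It also shows that $\zeta_c\ne1$, since at $\zeta=1$ we have $\tau<1/\ell<\tau_+$.

If $\zeta>\zeta_c$ belongs to $\cS$, Theorem \ref{order} gives $\lim\tau\le\tau_+(\zeta_c)<\tau_+(\zeta)$. Then $\lim\tau=\tau_-\ge-1$, so $\zeta\le\sqrt\ell$. Conversely, $[\zeta_c,\sqrt\ell\,]\subset\cS$ by Lemma \ref{vac}.
\end{proof}

\begin{proposition}[Location of $\zeta_c$]\label{loc}\leavevmode
\begin{enumerate}
\item[(i)] If $\ell\le4/3$, then $\zeta_c>\zeta_d$.
\item[(ii)] If $1/3\le\ell<3$, then $\zeta_c<\sqrt\ell$.
\item[(iii)] If $\ell\le2/11$, then $\zeta_c>\sqrt\ell$.
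\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $m=\ell\tau_0=(\ell+\zeta)/(3+\zeta)<1$. Then
\[
B_0(\tau_0)=\frac{\alpha m^2}{2\ell}+\frac\ell2-2+p+2\zeta+2p\xi.
\]
For $\ell\le1$ and $\zeta=\ell/3$, this is at most $\frac8{27}+\frac12-2+\frac14+\frac23+\frac16<0$. For $\zeta=1/3$ it equals
\[
\frac{(3\ell+1)^2}{80\ell}+\frac\ell2+\frac1{6\ell}-\frac{13}{12},
\]
which is convex in $\ell$ and negative at $\ell=1$ and $\ell=4/3$. Thus $\frac13\min\{\ell,1\}<\zeta_d<\frac12$.

At $\zeta_d$ we have $B_2(\tau_0)<0$, and \eqref{B1} becomes
\[
\frac{2\ell}\zeta B_1(\tau_0)=(2-p)\frac m\zeta\,(\ell+m-\xi m)+(1+p)m-\ell-4.
\]
If $\ell\le1$, then $m/\zeta\le4/3$ and $m\le3/7$. The right side is then at most $\frac53+\frac{12}7-4<0$. If $1\le\ell\le4/3$, then $p\ge1/4$, $\xi\ge1/4$, $m/\zeta\le3/2$ and $m\le11/21$. The right side is then at most
\[
\tfrac{21}8\big(\ell+\tfrac34m\big)+\tfrac43m-\ell-4\le\tfrac{13}6+\tfrac{317}{96}\cdot\tfrac{11}{21}-4<0.
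\]
Lemma \ref{bar}(ii) gives $\zeta_d\in\cF$.

(ii) At $\zeta=\sqrt\ell$ we have $h=0$, $\tau_-=-1$ and
\[
\tau_+=1+\frac2{\alpha\zeta},\qquad 1+\tau_b=\frac{2(1+\zeta)(2+\zeta^2)}{\zeta^2(3+6\zeta+\zeta^2)}.
\]
The inequality $\tau_b<\tau_+$ is equivalent to $\zeta^5+9\zeta^4+24\zeta^3+13\zeta^2-5\zeta-6>0$. For $\zeta^2\ge1/3$ the left side is at least $3\zeta-2/3>0$. By \eqref{tb} we can choose $a$ with $\max\{\tau_b,0\}<a<\min\{\tau_+,1/\ell\}$. Lemma \ref{bar}(i) then excludes both $\sqrt\ell\in\cF$ and $\sqrt\ell=\zeta_c$.

(iii) Now $\zeta=\sqrt\ell<3/7$. Hence $\alpha\zeta<36/35$ and $\theta:=\zeta\tau_+=\zeta+2/\alpha<1.27$. Thus $\ell\tau_+<1$, and \eqref{B1} gives
\[
2\zeta B_1(\tau_+)=(\alpha\zeta-1)\theta^2+2(\alpha\zeta+2)\theta\zeta+(\alpha\zeta+1)\zeta^2-4<0.05+3.3+0.38-4<0.
\]
Lemma \ref{bar}(ii) gives $\sqrt\ell\in\cF$.
\end{proof}

\subsection{The orbit connecting with $(U,Q)=(0,0)$}
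As supersonic barriers we use the parabolas
\begin{equation}\label{par}
\bar q=1-2jy+\beta y^2=Y(1+ay)+(\beta+a)y^2,\qquad a=1-2j.
\end{equation}
With $d$ and $e$ evaluated at $a$, we have on such a curve
\begin{gather}
\cP=y(d+\delta_1y+\delta_2y^2),\qquad \cL=y(e+e_1y),\nonumber\\
\delta_1=\alpha\beta-1+\xi(\alpha+1-6j),\qquad \delta_2=\xi(3\beta-1),\qquad e_1=2\xi+\zeta(1-\beta),\nonumber\\
\cR=\ell(j-\beta y)(d+\delta_1y+\delta_2y^2)-\bar q\,(e+e_1y).\label{res}
\end{gather}

\begin{lemma}[The approach to the origin]\label{origin}
Let $\zeta\in\cS$, and continue the vacuum orbit beyond the sonic point into the supersonic region $y<0$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\lambda\le2$, and for some $j\in[0,1/2]$ we have $q\le(1-jy)^2$ as long as $U>0$.
\item[(b)] $\sqrt\ell<\zeta<1$, and $\tau>\xi$ for $y<0$.
\end{enumerate}
Then the continuation is global, $U'<0<U$, and it behaves at $s=\infty$ as stated in Theorem \ref{T1}.
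\end{lemma}
\begin{proof}
In both cases the orbit stays away from the sonic line once it has left the sonic point.

In case (a), \eqref{bern} gives $\ell Q<U(2-U)$, so $U$ cannot vanish. On the curve $q=(1-jy)^2$, the function $\cP/y$ is concave. It is positive at $y=0$, and by \eqref{P} also at $U=0$. So $P<0$ on this curve for $0\le U<U_*$. As $P$ is affine in $Q$ and negative at $Q=0$ for $U>0$, it is negative below the curve too. Hence $W'$ has a positive lower bound on the relevant compact subsets of $0<U<U_*$.

In case (b) we have $0<Q<\xi UW$, so $U>0$. Also $G<0$, so $W'>U$ by \eqref{P}.

In both cases $U$ decreases to $0$ and $Q\to0$. Near the origin, \eqref{ds} is an analytic system for $U$ and $C=\sqrt Q$ of the form
\[
U'=-\lambda U-\ell\mu C^2+O(U^2+|U|C^2+C^4),\qquad C'=-\lambda C\big(1+O(|U|+C^2)\big).
\]
There are no resonances. By Poincar\'e's linearization theorem, $U$ and $C$ are analytic in $e^{-\lambda s}$, and $Ce^{\lambda s}$ has a positive limit. If $Ue^{\lambda s}\to0$, then $U=O(e^{-2\lambda s})$ and $U/Q\to\ell\mu/\lambda$. In case (a) this contradicts $2U\ge e^{-2s}$, which follows from \eqref{bern}. In case (b) it contradicts $U/Q>1/\xi>U_*>\ell\mu$.
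\end{proof}

\begin{proposition}[Continuation along the fast orbit]\label{cont}
Let $\zeta\in\cS$, and assume $\zeta<\sqrt3$ if $\ell\ge3$. Then the fast orbit satisfies (a) or (b) of Lemma \ref{origin}. If $\zeta>\sqrt\ell$, moreover, $\tau\ge\xi$ on the vacuum orbit.
\end{proposition}
\begin{proof}
Suppose first that $\zeta\le\sqrt\ell$. Then $\ell>2/11$ by Propositions \ref{S} and \ref{loc}(iii), and so $\lambda\le\lambda_M<2$. Put $j=(1-\tau_0)/2$. Then $j<1/2$ and $\alpha j=(2-p-p/\ell)/2<1$. Also $j\ge0$, because $\zeta(1-\ell)\le2\ell$. For $\beta=j^2$, formula \eqref{res} gives
\begin{gather*}
\cR=(1-jy)\big[B_0(\tau_0)-by+2j(\xi+\zeta j^2)y^2\big],\\
b=jB_0(\tau_0)+\ell j(1-j)(1-\alpha j)+\zeta\big[(1-2j)^2+j^2+2pj(1-j)\big]+2\xi>0.
\end{gather*}
So $\cR>0$ for $y<0$. The fast orbit starts below $(1-jy)^2$. This is clear if $\tau_+>\tau_0$, and it follows from \eqref{local} with $k=1$ if $\tau_+=\tau_0$. Thus (a) holds.

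Now let $\zeta>\sqrt\ell$, so that $\zeta=\zeta_c<1$. For $\tau=\xi$ we have $D=(1+3\xi)(1+\xi y)$, and therefore
\[
B(y,\xi)=(1+\xi y)\big[B_0(\xi)-2\xi(1-\zeta)y\big].
\]
If $B_0(\xi)\le0$, then $\xi\ge\tau_+$, and Lemma \ref{bar}(ii) gives $\zeta_c\in\cF$. Hence $B_0(\xi)>0$ and $\tau_+>\xi$. For $y<0$, the fast orbit starts below the curve $\tau\equiv\xi$ and cannot cross it. Thus (b) holds.

For $y>0$, the bracket decreases with $y$. If it is negative on an interval adjacent to $y=1$, then $\tau_b>\xi$, and $\tau>\xi$ on that interval. Where it is positive, the inequality $\tau\le\xi$ would persist up to the sonic point, contradicting $\tau\to\tau_+$. So $\tau\ge\xi$ throughout.
\end{proof}

\subsection{Existence/non-existence of collapsing cavities}
\begin{proof}[Proof of Theorem \ref{T2}]
(i) Here $\ell\ge3$. By Lemma \ref{first}, we only need to consider $\mu=\mu(\zeta)$ with $\zeta\le\sqrt\ell$. Lemma \ref{bar}(i) applies with $a=1/\ell$. If $\zeta<\sqrt3$, then $\zeta\in\cS$ by Lemma \ref{vac}, and Proposition \ref{cont} gives a collapsing cavity.

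Suppose that a collapsing cavity exists with $\zeta\ge\sqrt3$. By the barrier, its first sonic point is $(0,1)$, and $q<Y(1+y/\ell)$ before that point. Then \eqref{mass} gives
\[
\int_s^{s_*}\frac EW=-\ln(q^{\ell/2}Y)\ge\frac{\ell+1}2\,y(s).
\]
If $\zeta>\sqrt3$, the left side is negative near $s_*$ by \eqref{Estar}. If $\zeta=\sqrt3$, then $E$ is a positive multiple of $y$, and $y$ decreases by \eqref{turn}. The left side is then $o(y(s))$. Both cases are impossible. Finally, $1+\mu(\sqrt3)=(\ell+3)/(\ell+\sqrt3)$.

(ii)--(iv) Here $\ell<3$. Each $\zeta\in\cS$ yields a collapsing cavity by Lemma \ref{vac} and Propositions \ref{S} and \ref{cont}. Conversely, let $\zeta$ label the first sonic point of a collapsing cavity. By Lemma \ref{vac}, $\zeta\in\cS\cup\cF$.

Suppose that $\zeta\in\cF$. The orbit crosses $y=0$ while subsonic. Since $W'>0$ on that line, it must reach the sonic point from the side $W>W_*$. As $\zeta<1$, we have $E>0$ near $s_*$. By \eqref{turn}, $W'$ has one sign there, and this sign must be negative. By \eqref{mass}, $Q$ then increases, so $Q<W_*^2<W^2$ just before $s_*$. This contradicts Lemma \ref{first}.

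Hence $\Lambda(\gamma)=1+\mu(\cS)$. With $\lambda_c=1+\mu(\zeta_c)$, the claims follow from Propositions \ref{S}, \ref{loc} and \ref{cont}.

(v) For small $\ell$ we have $\zeta_c>\sqrt\ell$. On the subsonic part, Proposition \ref{cont} gives $UW/Q\le1/\xi<\sqrt\ell$. Also $U_*<\sqrt\ell$ and $\mu<2$. By \eqref{ds}, $U'+3U\to0$ as $\ell\to0$, uniformly where $U$ is bounded below. Thus $U\to e^{-3s}$ locally uniformly. The left side of \eqref{bern} is at most $2e^{2s}U$, so for every $s>\ln2$,
\[
\liminf_{\ell\to0}\,2(\lambda_c-2)\ge\frac{1-2e^{-s}}{1-e^{-s}}.
\]
Hence $\liminf\lambda_c\ge5/2$. Once $\lambda_c>2$, the left side of \eqref{bern} vanishes at $s=\infty$, and so
\[
2(\lambda_c-2)\int_0^\infty e^{2s}U\,ds=1.
\]
Fatou's lemma gives $\limsup\lambda_c\le5/2$.
\end{proof}

\section{Analytic cavities along the slow direction}\label{s4}
It remains to prove Theorem \ref{T1}. If $\ell<3$ and $\zeta_c>\zeta_d$, it follows from Propositions \ref{S} and \ref{cont}. By Proposition \ref{loc}(i), we may therefore assume that
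\begin{equation}\label{case}
4/3<\ell<4,\qquad\text{and}\qquad \zeta_c=\zeta_d\ \text{ if }\ell<3.
\end{equation}
We look for an analytic orbit with $\tau(0)=\tau_-$.

\subsection{A family of analytic orbits}
We take $a=\tau_-\ge0$ as the parameter. At $\zeta=0$ we have $B_0(a)=\frac\ell2(1-a)(1+3a)-2$. This is negative at $a=0$ because $\ell<4$. If $\ell<3$, let $a^0=\tau_0(\zeta_d)$. If $\ell\ge3$, let $a^0$ be the first positive zero of this expression.

By \eqref{mono}, for $0\le a<a^0$ the equation $B_0(a)=0$ determines a continuous function $\zeta(a)>0$, and $a=\tau_-(\zeta(a))<1/\ell$. As $a\nearrow a^0$, it tends to $\zeta_d$ if $\ell<3$ and to $0$ if $\ell\ge3$. For $\ell<3$ we also include the endpoint $a=a^0$. By \eqref{half}, $\zeta<1/2$. Hence $\zeta\in\cS$, $p<1/3$ and $7/3<\alpha<3$. Moreover $\lambda<2$ and $0\le\vartheta<2$, since \eqref{theta} gives
\begin{equation}\label{gap}
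\tfrac d2(2-\vartheta)=2\alpha a+p(1-1/\ell)+2p\xi>2\alpha a.
\end{equation}

Consider the parabolas \eqref{par} with $\beta=-\kappa a$ and $0\le\kappa\le1$. Since $B_0(a)=0$, formula \eqref{res} gives $\cR=\cR_1y+\cR_2y^2+\cR_3y^3$, where
\begin{equation}\label{Rs}
\begin{aligned}
\cR_1&=B_1+\tfrac{\ell d}2(\vartheta-1)(\beta+a),\\
\cR_2&=j\xi(\ell+4)+\beta\big[\ell-e+\zeta(7j-\alpha-1)\big]-\ell\alpha\beta^2,\\
\cR_3&=-2\xi\beta(1+\ell\beta)\ge0.
\end{aligned}
\end{equation}
For $\kappa=1$ we have $\cR=YB$, so $\cR_2=B_2-B_1$ there.

Suppose that $\cR_1=0$. The substitution $\tau=a+y(\beta+a+\chi)$ turns \eqref{scalar} into a Briot--Bouquet equation with $F_\chi=\vartheta-1<1$. We obtain an analytic orbit $q_{\rm an}=\bar q+O(y^3)$, which depends continuously on $(a,\kappa)$ within the set $\{\cR_1=0\}$. This includes the resonant value $\vartheta=1$.

\begin{proposition}[An analytic connection]\label{conn}
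Under \eqref{case}, there is $(a,\kappa)$ with $\cR_1=0$ for which $q_{\rm an}$ is the vacuum orbit. At this point $\beta<0$ and $\cR_2<0$.
\end{proposition}
\begin{proof}
We compare $q_{\rm an}$ with the vacuum orbit $q$ for small $y>0$, in three situations where $\cR_1=0$.

(A) \emph{If $\kappa=1$, then $q_{\rm an}<q$.} Here $B_1=0$, so $a>0$ by \eqref{B1}, and $\cR=YB_2y^2<0$. Thus $\tau_b>a$, and $q$ stays above $\bar q$. By \eqref{local}, $q_{\rm an}$ lies below $\bar q$.

(B) \emph{If $\cR_2\ge0$, then $q_{\rm an}>q$.} This includes $\beta=0$, where $\cR_2>0$. By (A) and \eqref{Rs}, we have $\bar q(1)=a+\beta>0$ and $\cR>0$ on $(0,1]$. So $q$ stays below $\bar q$, whereas $q_{\rm an}$ lies above it by \eqref{local}.

(C) \emph{If $\ell<3$ and $a=a^0$, then $q_{\rm an}\ge q$.} Both orbits have $\tau\to\tau_0$. Suppose that $\varepsilon=\tau-\tau_{\rm an}>0$. Since $B_0'\le0$ on $[\tau_0,\infty)$, $B_0(\tau_0)=0$ and $\tau_{\rm an}=\tau_0+O(y)$, equation \eqref{scalar} gives $\varepsilon_y\le K\varepsilon$ near $y=0$ for some constant $K$. Then $\varepsilon$ cannot tend to $0$ as $y\searrow0$, a contradiction.

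Now work on a rectangle $[0,a_e]\times[0,1]$ of parameters $(a,\kappa)$. On the edge $a=0$ we have $\cR_1=B_1<0$.

If $\ell\ge3$, then in the limit $a\nearrow a^0$ we have $\cR_1\ge\frac{\ell d}2a^2>0$ for all $\kappa$, by \eqref{B1} and $\vartheta\ge0$. We choose $a_e$ so close to $a^0$ that $\cR_1>0$ on the edge $a=a_e$.

If $\ell<3$, we take $a_e=a^0$. At the corner $(a_e,1)$ we have $\cR_1=B_1\ge0$, by Lemma \ref{bar}(ii) and $\zeta_d\notin\cF$. Equality is excluded by (A) and (C).

In both cases the zero set of $\cR_1$ separates the edge $a=0$ from the corner $(a_e,1)$. A rectangle is unicoherent, so some connected component of the zero set already separates them. This component meets both boundary arcs that join them. It therefore meets the edge $\kappa=1$, and it meets either the edge $\kappa=0$ or, only if $\ell<3$, the edge $a=a_e$.

Fix $y_0>0$ so small that all the orbits $q_{\rm an}$ of this compact component are subsonic graphs over $(0,y_0]$ with $D>0$. Distinct orbits do not cross. So the continuous function $q_{\rm an}(y_0)-q(y_0)$ is negative somewhere on the component by (A), and non-negative somewhere by (B) or (C). Hence it has a zero. The last assertion follows from (B).
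\end{proof}

\subsection{The supersonic continuation}
\begin{proof}[Proof of Theorem \ref{T1}]
Take the orbit of Proposition \ref{conn}. We show that it stays below its tangent $q=1-2jy$ for $y<0$. Since $1-2jy\le(1-jy)^2$, Lemma \ref{origin}(a) then completes the proof.

The orbit starts below the tangent because $\beta<0$. By \eqref{Rs} and $\cR_1=0$, the tangent has the residual
\begin{equation}\label{tan}
y\Big[\tfrac{\ell d}2(\vartheta-1)|\beta|+j\xi(\ell+4)y\Big].
\end{equation}
If $\vartheta\le1$, this is positive for all $y<0$, and we are done. Let $\vartheta>1$.

\emph{Step 1: bounds on the parameters.} By \eqref{theta}, $3\alpha a<1$. So $a<1/7$ and $3/7<j<1/2$. From $\cR_1=0$ we get $B_1\le0$. As a function of $\beta$, the coefficient $\cR_2$ is concave. It is positive at $0$ and negative at our value of $\beta$. Its value $B_2-B_1$ at $-a$ is therefore no larger than $\cR_2$, and
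\begin{equation}\label{R2}
-2a\xi\le B_2\le B_2-B_1\le\cR_2<0.
\end{equation}
Concavity also gives $0>-2a\xi+(1-\kappa)j\xi(\ell+4)$. Hence $\frac78a<|\beta|\le a$.

Next, $B_0(a)=0$ means that $\ell jd=e$, and $e<2$. Inserting $-2a\xi<B_1\le0$ into \eqref{B1} yields
\[
\xi(\ell+4)\ge\ell ad,\qquad \xi<\frac{\ell a(1+a)d}{\ell+4-4a}<\frac{16/3}{100/21}\,a=1.12\,a<0.16.
\]
By the first of these inequalities, \eqref{tan} is positive for $y\le-7/6$.

\emph{Step 2: the range $-7/6\le y<0$.} Put $\omega=a/2$ and $\hat q=\bar q-\omega y^3$. In this range $\hat q$ lies below the tangent, since $|\beta|>\frac76\omega$. Its residual $\hat\cR$ satisfies
\[
\hat\cR/y^2=\cR_2+\cR_3y+\omega(k_0+k_1y+k_2y^2)-\omega^2y^2\big(\tfrac32\ell\alpha+\tfrac72\zeta y\big),
\]
where
\begin{gather*}
k_0=\tfrac{\ell d}2(2-\vartheta),\qquad k_2=2\xi-\tfrac12\zeta+\tfrac{11}2\zeta\beta,\\
k_1=\tfrac52\ell\alpha\beta-\tfrac32\ell+e+\zeta\big(\tfrac32(\alpha+1)-10j\big).
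\end{gather*}
By \eqref{gap} and \eqref{R2},
\[
\cR_2+\omega k_0>\ell\alpha a^2-2.24\,a^2>0.
\]
Write $z=-y\in(0,7/6]$. Step 1, together with $e\le\ell d/2$ and $4/3<\ell<4$, gives
\[
-\frac{k_1}\ell\ge1+\tfrac{27}{16}\alpha a-\tfrac{43}{21}\xi,\qquad
\frac{k_2z}\ell\ge-\tfrac{11}{12}\xi,\qquad
\frac{\cR_3}{\omega\ell}\le3\xi,\qquad
\tfrac32\alpha\omega z\le\tfrac78\alpha a.
\]
Adding these bounds, we find $\hat\cR/y^2>\omega\ell z(1-6\xi)>0$.

By \eqref{local}, the orbit starts below $\hat q$. It therefore stays below $\hat q$ until $y=-7/6$, and below the tangent afterwards. It cannot return to $y>-7/6$, because $W'>0$ below the tangent, as shown in the proof of Lemma \ref{origin}.
\end{proof}

\section{Interpretation of the results}\label{s5}
Theorem \ref{T1} gives an analytic flow in which a physical vacuum boundary collapses with unbounded speed. It covers the monatomic gas, $\gamma=5/3$, and Hunter's model of water, $\gamma=7$. The threshold $3/2$ of \cite{H63} enters the proof as the condition that $B_0(0)<0$ at $\zeta=0$.

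For $\gamma=7$, the equations and boundary conditions allow a whole interval of exponents. The least of them carries an analytic solution, which enters the sonic point along the fast direction. This resembles the selection of a pushed front as the travelling wave of minimal speed. For $\gamma\ge12$ no selection is needed, and the incompressible law $R\propto(-t)^{2/5}$ is recovered in the limit.

Some questions remain. The computations in \cite{BK,L} place the change from an interval to a single exponent near $\gamma=8.5$, while Theorem \ref{T2} leaves the alternative undecided for $7<\gamma<12$. For $\gamma\le3/2$ we have constructed only Lipschitz solutions. We have not counted the analytic solutions when $\Lambda(\gamma)$ is an interval, and we make no claim about their stability.

\end{document}
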